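\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sfA}{\mathsf{A}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}

\title{Joints among horizontal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the approximate joints formed by $N$ smooth curves tangent to a distribution that obeys the H\"ormander condition. At scale $\delta$ we obtain the bound $\delta^{-\eps}N^{Q/(Q-1)}$, where $Q$ is the homogeneous dimension, and this exponent is sharp for every distribution. In rank two, a joint needs only two curves. In higher rank, we require a bounded number of transversal curves, depending on $\eps$. As a consequence, we obtain a multilinear Kakeya theorem, in broad form, in sub-Riemannian geometries of every rank and step. Neither the distribution nor the curves need be algebraic.
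\end{abstract}

\maketitle

\section{Introduction}

This article concerns the form that two classical results take when curves may move only in certain directions. One is the joints theorem \cite{GK,KSS,Qu}, by which $N$ lines in $\R^n$ form $O(N^{n/(n-1)})$ joints. The other is its counterpart for tubes, the multilinear Kakeya theorem \cite{BCT}.

Huang, Stovall and Tammen \cite{HST} showed that the bound $N^{n/(n-1)}$ persists for polynomial flows whose directions span only after taking Lie brackets. They asked whether it can be improved when there are fewer than $n$ directions. We determine the sharp exponent for the $\delta$-discretized form of this problem in rank two and, for sufficiently rich joints, in every rank. The curves will be arbitrary smooth horizontal curves, which need not be flows of fixed vector fields or belong to a finite-dimensional family.

Let $X_1,\dots,X_m$, with $m\ge2$, be smooth, pointwise linearly independent vector fields on an open set $U\subseteq\R^n$. For a word $w=(w_1,\dots,w_k)$ in the letters $1,\dots,m$, we put $|w|=k$ and
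\[
X_w:=[X_{w_1},[X_{w_2},\dots,[X_{w_{k-1}},X_{w_k}]\dots]],
\]
and we let $\deg w\in\mathbb Z^m$ count the occurrences of each letter. For an $n$-tuple $I$ of words, $X_I$ is the corresponding matrix, and $|I|$ and $\deg I$ are the sums of the lengths and of the degrees.

\begin{definition}
The vector fields obey the \emph{H\"ormander condition} if the $X_w$ span $\R^n$ at every point. Their \emph{homogeneous dimension} is then
\[
Q:=\min\{|I|:\det X_I\not\equiv0\}.
\]
\end{definition}

We assume the H\"ormander condition throughout, and we write $\varrho$ for the Carnot--Carath\'eodory distance. Note that $Q\ge 2n-m$. Fix a compact set $K\subset U$, a number $T>0$, and constants $A_1,A_2,\dots$.

\begin{definition}
A curve $\gamma:[-2T,2T]\to K$ is \emph{admissible} if $\dot\gamma=\sum_ju_j(t)X_j(\gamma)$, where $|u|=1$ and $|u^{(k)}|\le A_k$ for all $k$. It is \emph{$\delta$-incident to $p$ in the direction $u(t)$} if $|t|\le T$ and $\varrho(p,\gamma(t))\le\delta$. For $r\ge m$, a point $p$ is a \emph{$(\delta,\vartheta,r)$-joint} of a family $\cL$ if curves of $\cL$ are $\delta$-incident to $p$ in $r$ directions, any $m$ of which have determinant at least $\vartheta$ in absolute value.
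\end{definition}

Below, $\cL$ is a family of $N$ admissible curves, $0<\delta<1$, and separation refers to $\varrho$.

\begin{theorem}[Joints in any rank]\label{T:any}
Fix $r\ge m$ and $\vartheta,\eps>0$. Every $\delta$-separated set $\cJ$ of $(\delta,\vartheta,r)$-joints of $\cL$ satisfies
\[
\#\cJ\lesssim\delta^{-\eps}\bigl(\delta^{-\frac{m-1}{r-m+1}}N\bigr)^{\frac Q{Q-1}}.
\]
In particular, $\#\cJ\lesssim\delta^{-2\eps}N^{Q/(Q-1)}$ once $r\ge m+2m/\eps$.
\end{theorem}

In rank two we need no additional curves, and the angle may be small.

\begin{theorem}[Joints in rank two]\label{T:two}
Let $m=2$, $\eps>0$ and $\delta\le\vartheta\le1$. Every $(\delta/\vartheta)$-separated set $\cJ$ of $(\delta,\vartheta,2)$-joints of $\cL$ satisfies
\[
\#\cJ\lesssim\delta^{-\eps}N^{\frac Q{Q-1}},
\]
with an implicit constant independent of $\vartheta$.
\end{theorem}

Both results can be stated with multiplicities. Following the broad norms of Guth \cite{GuthII}, fix $\vartheta>0$ and an integer $A\ge1$. Let $\mu_A(p)$ be the minimum, over linear hyperplanes $H_1,\dots,H_A\subset\R^m$, of the number of curves of $\cL$ that are $\delta$-incident to $p$ in a direction at distance at least $\vartheta$ from every $H_i$.

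\begin{theorem}[Sub-Riemannian multilinear Kakeya]\label{T:kakeya}
For each $\eps>0$ there is $A=O_m(1+\eps^{1-m})$ such that every $\delta$-separated set $\cP$ satisfies
\[
\sum_{p\in\cP}\mu_A(p)^{\frac Q{Q-1}}\lesssim\delta^{-\eps}N^{\frac Q{Q-1}}.
\]
If $m=2$, one may take $A=1$.
\end{theorem}

For $m=n$ this is a broad form of the theorem of Bennett--Carbery--Tao. For $m<n$ the exponent is strictly smaller than $n/(n-1)$, and we will see that it cannot be lowered.

Our results have two limitations. They apply to exact joints only when the joints are separated, because of the factor $\delta^{-\eps}$. Also, for $m\ge3$ we do not obtain the sharp bound with $r=m$.

\subsection*{Notation}
We write $A\lesssim B$ for $A\le CB$. Unless we say otherwise, $C$ may depend on the vector fields and on $K$, $T$, $(A_k)$, $\eps$, $r$ and $\vartheta$. We put $\one=(1,\dots,1)$.

\subsection*{Outline of paper}
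Section~\ref{S:back} reviews earlier work and describes the method, and Section~\ref{S:ex} gives examples. Section~\ref{S:prelim} sets up a notion of dimension and the geometry of multi-parameter balls. Our central inequality, for exact flows, is proved in Section~\ref{S:rigid}. We deduce Theorem~\ref{T:any} in Section~\ref{S:any}, and Theorems~\ref{T:two} and~\ref{T:kakeya} in Section~\ref{S:two}.

\section{Background and motivation}\label{S:back}

\subsection{Continuum analogues}
Tao--Wright \cite{TW} and Stovall \cite{St} determined, up to endpoints, the $L^p$ bounds for forms $\int\prod_j f_j\circ\pi_j$ in which the fibers of $\pi_j$ are the integral curves of $X_j$. A tuple $I$ with $\det X_I\ne0$ gives exponents with $\sum_j1/p_j=|I|/(|I|-1)$. Our exponent is thus the one predicted by the continuum theory. An example in \cite[Section 3.2]{HST} is directed against this prediction for perturbed flows. Its excess is logarithmic, so it is compatible with our bounds.

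In the first Heisenberg group, where $Q=4$, Galanos \cite{Ga} proved a bilinear Kakeya inequality of homogeneous degree $3/2$ and conjectured that the sharp degree is $4/3$. He also records an observation of F\"assler that the naive product form of the inequality fails. Theorem~\ref{T:kakeya} has the conjectured degree, although it does not give the product form with linear terms that he proposes.

\subsection{Prior discrete bounds}
The link between Heisenberg geometry and $\delta$-discretized incidences appears in work of F\"assler--Orponen--Pinamonti \cite{FOP}. Joints of horizontal curves in the Heisenberg group correspond to tangencies of plane curves. For these, the exponent $3/2$ is due to Wolff \cite{Wo} in the case of circles, and to Ellenberg--Solymosi--Zahl \cite{ESZ} for exact tangencies of algebraic curves. Maldague and Ortiz improved it for well-spaced circles; see the discussion in \cite{Ga}. For approximate tangencies of order $k$, Zahl \cite{Za} obtained the exponent $(k+2)/(k+1)$ and left its sharpness open.

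The exponents in \cite{ESZ,Za}, and the joints bound of \cite{HST}, all equal $n/(n-1)$. They come from counting polynomials in $n$ variables, and that count does not detect $Q$.

\subsection{The method}
We use no polynomial method. We measure the entropy of a typical joint in multi-parameter Carnot--Carath\'eodory balls, in the spirit of local entropy averages \cite{HS}.

There are two main points. First, as the radii vary, brackets of different degrees shrink at different speeds. This forces the corresponding digits of the joint to be independent at almost every scale. Second, given this independence, moving along a flow of $X_i$ transfers entropy from the direction $X_{w}$ to the direction $[X_i,X_w]$. The mechanism is reminiscent of the high entropy method of Einsiedler--Katok \cite{EK}.

We pass from flows to general curves by freezing directions, as in the induction on scales in \cite{BCT,GuthS}. This works at scales where $m$ transversal curves branch at once. In rank two, the two curves may branch at different scales, and we use a dichotomy. Either the longer curves are parallel enough to be treated as flows, or two of them form a joint in a jet space, whose homogeneous dimension is at least $Q$.

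\section{Examples and questions}\label{S:ex}

\subsection{Sharpness}
Suppose that the interior of $K$ contains a point at which some $\det X_I$ with $|I|=Q$ is nonzero, and that $T$ is small. Near that point, $\varrho$-balls of radius $\delta$ have volume comparable to $\delta^Q$ \cite{NSW}. Fix $r$ directions $u$ in general position. For each, take about $\delta^{1-Q}$ integral curves of $\sum u_jX_j$ with random initial points.

Each curve meets a given $\delta$-ball near the point with probability $\gtrsim\delta^{Q-1}$. Indeed, flowing the ball by multiples of $C\delta$ gives $\gtrsim\delta^{-1}$ disjoint sets of comparable volume. So we expect $\gtrsim\delta^{-Q}$ separated joints, and the exponent $Q/(Q-1)$ cannot be lowered.

In a Carnot group with rational structure constants there are also exact examples. A word ball of radius $k$ in a lattice has about $k^Q$ points, and it is covered by $O(k^{Q-1})$ lines in each rational horizontal direction.

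\subsection{Exact joints in rank two}
Suppose that the joints are exact, that they are $N^{-B}$-separated, and that the angles are at least $N^{-B}$. Theorem~\ref{T:two}, with $\vartheta=N^{-B}$ and $\delta=N^{-2B}$, gives
\[
\#\cJ\lesssim_{B,\eps}N^{\frac Q{Q-1}+\eps}.
\]
The Heisenberg group, the moment curve and the restricted X-ray transform are the three perturbed problems discussed in \cite[Section 3]{HST}. All have rank two and $Q=1+\binom n2$. For separated joints, the exponent $1+\frac1{n-1}$ of \cite{HST} therefore improves to $1+\frac2{n(n-1)}$.

\subsection{Tangencies}
In the space of $k$-jets of maps $\R\to\R^d$, the jets of graphs are horizontal curves. Here $m=d+1$ and $Q=1+d\binom{k+2}2$. For $d=1$, a $\delta$-ball corresponds to a curvilinear $\delta\times\delta^{k+1}$ rectangle. A joint is such a rectangle tangent to two graphs whose derivatives of order $k+1$ are separated. For these rectangles we obtain the exponent $1+\frac2{(k+1)(k+2)}$, in place of the exponent $1+\frac1{k+1}$ of \cite{Za}. Theorem~\ref{T:any} gives the corresponding sharp exponent for rich tangencies of space curves.

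\subsection{Higher rank}
In the Heisenberg group of dimension $n=2d+1$, the exponent is $1+\frac1n$. In the free group of step two on $m$ generators, it is $1+\frac1{m^2-1}$.

We expect that $r=m$ always suffices in Theorem~\ref{T:any}, with no loss beyond $\delta^{-\eps}$. The obstacle is that two families of curves may generate a third direction through a plane field that is Lipschitz but not smooth. This cannot happen in rank two.

\section{Dimension and multi-parameter balls}\label{S:prelim}

\subsection{Coarse dimension}
To avoid repeated pigeonholing, we pass to a limit of counterexamples. Suppose that Theorem~\ref{T:any} or~\ref{T:two} fails, and take a sequence of configurations along which the ratio of the two sides tends to infinity. Since $\#\cJ\le\delta^{-O(1)}$, we have $\delta\to0$ and $N\le\delta^{-O(1)}$.

We work in a sufficiently saturated nonstandard extension, and we fix a configuration of infinite index. An object is \emph{definable over} a finite tuple $C$ if it is first-order definable from $C$, this index, and standard objects. Choice functions are standard, so arbitrary choices can be made definably. Exponents of $\delta$ and implicit constants are always standard.

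Write $A\lessapprox B$ if $A\le\delta^{-\eta}B$ for all standard $\eta>0$, and $A\approx B$ if $A\lessapprox B\lessapprox A$. A quantity is \emph{negligible} if its size is at most $\delta^\kappa$ for some $\kappa>0$. Let $\val x$ be the standard part of $\log|x|/\log\delta$, and set
\[
\dd(a\mid C):=\inf\{-\val\#S:\ a\in S,\ S\text{ hyperfinite and definable over }C\}.
\]
This is Hrushovski's coarse dimension \cite{Hr}; see also \cite[Section 2.1]{BB}. It is continuous in the sense of those papers, because cardinalities are definable here. It behaves like normalized entropy, and we use the following standard properties.
\begin{itemize}
\item[(D1)] $\dd(a,b\mid C)=\dd(a\mid C)+\dd(b\mid a,C)$, and $\dd(a\mid C,C')\le\dd(a\mid C)$.
\item[(D2)] A nonempty definable hyperfinite set $S$ contains an element $a$ with $\dd(a)=-\val\#S$.
\item[(D3)] Every $a$ has an \emph{independent copy} over $C$. This is an $\hat a$ of the same type over $C$ with $\dd(\hat a\mid a,C)=\dd(a\mid C)$.
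\end{itemize}
A copy satisfies the same estimates over $C$ as the original and has the same dimensions. By (D1), functions of an independent copy are also independent of $a$ over $C$. We say that $C$ \emph{determines} $a$ if $\dd(a\mid C)=0$, and that two tuples are \emph{equivalent} if each determines the other.

For bounded real $x$, let $[x]_s$ be the dyadic interval containing $x$ whose length lies in $(\delta^s/2,\delta^s]$. The function $s\mapsto\dd([x]_s\mid C)$ is nondecreasing and $1$-Lipschitz. We say that $x$ \emph{branches at $s$ over $C$} if this function is larger at every $s'>s$ than at $s$.

Suppose that $x$ branches at $s$ over $C$. Let $y$ be either a complex number definable over $(C,[x]_s)$ or an independent copy of $x$ over $(C,[x]_s)$. Then
\begin{equation}\label{E:branch}
|x-y|\gtrapprox\delta^s,
\end{equation}
since otherwise $(C,[x]_s,y)$, and hence $(C,[x]_s)$, would determine some $[x]_{s+\eta}$.

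\subsection{Balls}
From now on, $X_1,\dots,X_m$ denote the vector fields of a system of the following kind.

\begin{definition}\label{D:tame}
A \emph{tame system near $p$} consists of smooth vector fields $X_1,\dots,X_m$ and functions $x_1,\dots,x_m$, on a Euclidean ball of radius $\approx1$ whose concentric half contains $p$, such that:
\begin{itemize}
\item the fields, the functions and all their derivatives are $\lessapprox1$;
\item $X_jx_j=1$, and $X_jx_k=0$ for $j\ne k$;
\item $|\det X_I|\gtrapprox1$ for some standard tuple $I$;
\item every tuple $I$ with $\det X_I\not\equiv0$ has $|I|\ge Q$.
\end{itemize}
The ambient dimension, still denoted by $n$, is arbitrary.
\end{definition}

The original distribution is locally a graph over a coordinate plane $\R^m$, so it has a frame of this kind. The homogeneous dimension is the minimum over points of $\sum_{k\ge0}(n-n_k)$, where $n_k$ is the dimension of the span of the words of length at most $k$. It is therefore independent of the frame.

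For $s\in(0,\infty)^m$, put $Z_w:=\delta^{\langle s,\deg w\rangle}X_w$. Choose $M$ so large that each $Z_w$ with $|w|>M$ is a combination of the $Z_v$, $v\in I$, with coefficients that are negligible together with their derivatives. Here $I$ is the tuple in Definition~\ref{D:tame}, and $M$ can be chosen locally uniformly in $s$. Define
\[
|v|_s:=\min\Bigl\{|c|:v=\sum_{|w|\le M}c_wZ_w\Bigr\},
\]
and let $\rho_s$ be the associated distance. For $s\le s'$,
\begin{equation}\label{E:compare}
\rho_s\le\rho_{s'}\le\delta^{-M\|s'-s\|_\infty}\rho_s .
\end{equation}
The following result applies to the family $(Z_w)_{|w|\le M}$. It is due to Street \cite[Section 4]{Str}, building on \cite{NSW,TW}.

\begin{lemma}\label{L:chart}
Let $Z_1,\dots,Z_q$ be smooth vector fields that span $\R^n$ on an open set, with $[Z_i,Z_j]=\sum_kc_{ij}^kZ_k$. Suppose that the unit ball about $y$ in the associated distance is relatively compact in that set. Then there is a diffeomorphism $\Phi$ from the Euclidean unit ball onto a set containing the ball of radius $c$ about $y=\Phi(0)$. The fields $\Phi^*Z_i$ are bounded in each $C^k$, and some $n$ of them have determinant at least $c$ throughout. Each constant depends only on $n$, $q$, and upper bounds for finitely many derivatives of the $Z_i$ and the $c_{ij}^k$.
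\end{lemma}

In these \emph{charts}, $\rho_s$ is comparable to the Euclidean distance, and the transition maps have bounded derivatives. For $L\ge0$, let $[p]_{s,L}$ be the point nearest to $p$ in a definable maximal $c'\delta^L$-separated set for $\rho_s$. Here $c'$ is a small standard constant. Write $[p]_s=[p]_{s,0}$.

Applying the lemma at the scales $s-\eta\one$ and using \eqref{E:compare}, we obtain the following facts.
\begin{itemize}
\item[(B1)] If $C$ locates $p$ within $\rho_s$-distance $\lessapprox\delta^L$, then $C$ determines $[p]_{s,L}$. The function $\dd([p]_{s,L}\mid C)$ is nondecreasing and locally Lipschitz in $(s,L)$.
\item[(B2)] For $|u|\lessapprox1$, the flow $e^{uZ_j}$ distorts $\rho_s$ by a factor $\lessapprox1$. Consequently, a path from $y$ with velocity $a(t)Z_j+e(t)$ and $\int|a|\lessapprox1$ ends within distance $\lessapprox\int|e|_s$ of $e^{(\int a)Z_j}y$.
\end{itemize}
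For the last statement, pull the path back by the flow.

\section{An inequality for exact flows}\label{S:rigid}

\begin{proposition}\label{P:rigid}
Consider a tame system near $p$, definable over $C$, and let $0<\alpha_j<\beta_j$ for $1\le j\le m$. Suppose that for each $j$ there are a tuple $\ell_j$ and an integral curve $\Gamma_j$ of $X_j$, definable over $(C,\ell_j)$, with $\rho_\beta(p,\Gamma_j)\lessapprox1$. Put $a_j(t):=\dd([x_j(p)]_t\mid C,\ell_j)$. Then
\[
\dd([p]_\beta\mid C)-\dd([p]_\alpha\mid C)\ge Q\min_j\bigl(a_j(\beta_j)-a_j(\alpha_j)\bigr).
\]
\end{proposition}

In this section, all dimensions are taken over $C$, which we suppress. Put $F(s,L):=\dd([p]_{s,L})$ and $F(s):=F(s,0)$. Let $S_j$ be the set of points of $(\alpha_j,\beta_j)$ at which $x_j(p)$ branches over $\ell_j$, and let $S:=\prod S_j$.

\begin{lemma}\label{L:derivative}
For almost every $s\in S$ there is $b\in\mathbb Z_{\ge0}^m$ with $\sum b_j\ge Q$ such that $\partial_jF(s)\ge b_ja_j'(s_j)$ for all $j$.
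\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:rigid}, assuming Lemma~\ref{L:derivative}]
For $a_j(\alpha_j)<\tau_j<a_j(\beta_j)$, let $\sigma_j(\tau_j)$ be the largest $t$ with $a_j(t)=\tau_j$. This map takes values in $S_j$, pushes Lebesgue measure forward to $a_j'\,dt$, and has derivative $1/a_j'(\sigma_j)$ almost everywhere. So for almost every $\tau$, the function $F\circ\sigma$ has derivative at least $\sum b_j\ge Q$ in the direction $\one$.

This function is monotone. On almost every segment parallel to $\one$, it therefore increases by at least $Q$ times the increment of each coordinate. Now let the initial point tend to $(a_j(\alpha_j))_j$.
\end{proof}

The rest of the section proves Lemma~\ref{L:derivative}.

\subsection{Generic scales}
Call $I$ \emph{minimal} at $s$ if it minimizes $\langle s,\deg I\rangle+\val\det X_I(p)$. Only finitely many tuples compete. Outside a finite union of hyperplanes, the set of minimal tuples is locally constant, and they have a common degree $b$, with $\sum b_j\ge Q$. Fix a closed box $R\subset\prod(\alpha_j,\beta_j)$ that avoids these hyperplanes and meets $S$. It suffices to work on $R$.

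Call a word \emph{active} if it belongs to a minimal tuple. Let $I$ be minimal. By Cramer's rule, there is $\kappa>0$, uniform for $s\in R$, such that for every word $w$,
\begin{equation}\label{E:cramer}
Z_w(p)=\sum_{v\in I}c_vZ_v(p),\qquad |c_v|\lessapprox1,
\end{equation}
with $|c_v|\le\delta^\kappa$ unless $w$ is active and $\deg v=\deg w$. Thus $Z_I(p)$ has determinant $\approx1$ in a chart. Moreover, $|Z_w(p)|_s$ is $\approx1$ for active words and negligible for the others. We divide $I$ into \emph{blocks} of words of equal degree.

Brackets annihilate the functions $x_k$, so every minimal tuple contains all $m$ one-letter words. By the Jacobi identity, a bracket containing the letter $j$ is a linear combination of brackets of the same degree that end in $j$. Expanding the determinant, we find for each $j$ a minimal tuple in which every word containing $j$ ends in $j$.

Decreasing $\kappa$, we also have $\rho_s(p,\Gamma_j)\le\delta^\kappa$ on $R$, by \eqref{E:compare}. We take $L\in[L_1,2L_1]$, with $L_1$ small compared to $\kappa$. The parameter $\lambda$ below will tend to $0$ first.

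\subsection{Independence of the blocks}
Fix a minimal $I$, and let $e(s,L):=(\langle s,\deg v\rangle+L)_{v\in I}$. Suppose that $e\in\R^I$ is within $L/10$ of $e(s,L)$ in each coordinate. Consider the set of points reached from $p$ in unit time with velocities $\sum c_v\delta^{e_v}X_v$, where $|c_v|\le1$.

In the chart at $[p]_{s,L/2}$, the fields $Z_v$ are constant up to $O(\delta^{L/2})$ on the region in question. The set just described is therefore comparable to a box in linear coordinates whose axes are the $Z_v$ at the center of the chart. Let $H(e)$ be the dimension of the pair consisting of $[p]_{s,L/2}$ and the dyadic box of this shape that contains $p$.

The set of reachable points depends only on $e$, so $H(e)$ does not depend on the choice of $(s,L)$. Also $H(e(s,L))=F(s,L)$. The function $H$ is Lipschitz and, by (D1), it is locally submodular:
\[
H(e\vee e')+H(e\wedge e')\le H(e)+H(e').
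\]

Fix an ultrafilter along which $\lambda\downarrow0$. All limits in $\lambda$ will be weak-$*$ limits in $L^\infty(R\times[L_1,2L_1])$ along it. For rational $\xi\in\R^I$, put
\[
h_{s,L}(\xi):=\lim\lambda^{-1}\bigl[H(e(s,L)+\lambda\xi)-H(e(s,L))\bigr].
\]
For almost every $(s,L)$, the function $h=h_{s,L}$ extends to a Lipschitz submodular function on $\R^I$.

Translating $(s,L)$ by $O(\lambda)$ does not affect weak-$*$ limits. Hence, almost everywhere,
\begin{equation}\label{E:translate}
h(\xi+e(\sigma,t))=h(\xi)+\langle\sigma,\nabla_sF(s,L)\rangle+t\,\partial_LF(s,L)
\end{equation}
for all $\xi\in\R^I$ and $(\sigma,t)\in\R^{m+1}$.

\begin{lemma}\label{L:split}
Almost everywhere, $h(\xi)=\sum_Bh(\xi1_B)$, where $B$ runs over the blocks of $I$.
\end{lemma}

\begin{proof}
Choose $\sigma$ so that $d_v:=\langle\sigma,\deg v\rangle$ takes different values on different blocks. Let $(h_{vw})$ be the Hessian of a mollification of $h$. By submodularity, $h_{vw}\le0$ for $v\ne w$. By \eqref{E:translate}, the Hessian annihilates $\one$ and $d$. Therefore
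\[
\sum_{v,w}h_{vw}(d_v-d_w)^2=2\sum_vd_v^2\sum_wh_{vw}-2\sum_vd_v\sum_wh_{vw}d_w=0.
\]
So $h_{vw}=0$ whenever $v$ and $w$ lie in different blocks. Remove the mollification and use $h(0)=0$.
\end{proof}

\subsection{Transport along a flow}
Fix an integer $k\ge1$, and put
\[
L':=L+k\lambda,\qquad c:=[p]_{s,L},\qquad W:=[p]_{s,L'}.
\]
For a subspace $E$ of the tangent space, let $W/E$ record $c$ and the position of $p$ modulo $E$, to precision $\delta^{L'}$, in the chart at $c$. We write $Z_w$ also for the line that it spans at $c$.

Tilting $E$ by an angle $\lessapprox\delta^{k\lambda}$ replaces $W/E$ by an equivalent tuple. Since $L'<2L$, maps with bounded second derivatives may be treated as affine on the cell of $c$.

For an active word $w$, define
\[
\phi_w^k:=\lim\lambda^{-1}\dd(W\mid W/Z_w).
\]
If $w\in I$, then $\phi_w^k=h(k\one)-h(k\one-k1_w)$. If $B$ is the block of $w$, Lemma~\ref{L:split} gives
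\begin{equation}\label{E:phi}
\phi_w^k=h(k1_B)-h(k1_B-k1_w).
\end{equation}

The pair $(\ell_j,[x_j(p)]_{s_j+L})$ determines $W/Z_j$, because $p$ lies within $\delta^\kappa$ of $\Gamma_j$. Also $W$ determines $[x_j(p)]_{s_j+L'}$. Thus
\begin{equation}\label{E:base}
\phi_j^k\ge k\,a_j'(s_j+L).
\end{equation}
The next lemma carries this bound to longer words.

\begin{lemma}\label{L:transport}
If $w=(i,w')$ is active, then so is $w'$, and
\[
\int_{R\cap S}\int_{L_1}^{2L_1}(\phi_{w'}^k-\phi_w^k)_+\,dL\,ds\lesssim L_1^2 .
\]
\end{lemma}

\begin{proof}
Fix $s_i\in S_i$, and let $J:=[x_i(p)]_{s_i}$. Let $\hat p$ be an independent copy of $p$ over $(\ell_i,J)$. We mark with a hat the objects attached to $\hat p$. Let $q$ be the point of $\Gamma_i$ at which $x_i$ equals the left endpoint of $J$. These choices do not depend on $L$, $\lambda$ or the other coordinates of $s$.

Put $u:=\delta^{-s_i}(x_i(p)-x_i(\hat p))$. By \eqref{E:branch}, $1\lessapprox|u|\le1$. Moreover, $p=e^{uZ_i}\hat p$ up to an error $\lessapprox\delta^\kappa$.

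\smallskip
\emph{Step 1: the transported direction.}
Let $V$ be the pushforward of $Z_{w'}(\hat p)$ under $e^{uZ_i}$. Long brackets are negligible, so Taylor's formula gives
\[
V=\sum_{l=0}^M\frac{(-u)^l}{l!}(\ad Z_i)^lZ_{w'}(p)+\text{negligible terms}.
\]
Take a minimal $I$ containing $w$, and let $B$ be the block of $w$. Let $E$ be the span of the $Z_v$ with $v\in I\setminus B$; it contains $Z_i$. Only the term $l=1$ has the degree of $w$. So \eqref{E:cramer} gives
\[
V\equiv-uZ_w(p)\pmod E
\]
up to a negligible error. In particular $V$ is not negligible, and neither is $Z_{w'}(\hat p)$. Since $\hat p$ has the same type as $p$, the word $w'$ is active.

\smallskip
\emph{Step 2: comparing dimensions.}
Put $D:=\dd(W/E\mid W/(E+Z_w))$. By \eqref{E:phi}, $\lambda^{-1}D$ tends to $\phi_w^k$. The pair $(c,\hat c)$ locates $u$, and hence $V$, to precision $\delta^L$.

Given $\hat c$, the tuple $W/(Z_i+V)$ determines $W/(E+Z_w)$ by Step 1. Together with $W/E$, it also determines $W/Z_i$, because $V$ has size $\approx1$ modulo $E$. Therefore
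\[
D\ge\dd\bigl(W/Z_i\mid W/(Z_i+V),\hat c\bigr)=\dd\bigl(\hat W/Z_i\mid\hat W/(Z_i+Z_{w'}),c\bigr).
\]
The equality holds because the flow identifies the two cells modulo $Z_i$. By (D1), the right side is at least
\[
\dd\bigl(\hat W/Z_i\mid\hat W/(Z_i+Z_{w'})\bigr)-\mathcal E,\qquad
\mathcal E:=\dd(\hat W/Z_i\mid\hat c)-\dd(\hat W/Z_i\mid\hat c,c).
\]
Since $X_w\ne0$, we have $w'\ne(i)$, and so $Z_i$ and $Z_{w'}$ lie in different blocks. Hence $\hat W/Z_i$ and $\hat W/Z_{w'}$ together determine $\hat W$. Conditioning further on $\hat W/Z_{w'}$, and using the equality of types, we obtain
\begin{equation}\label{E:transport}
D\ge\dd(W\mid W/Z_{w'})-\mathcal E.
\end{equation}

\smallskip
\emph{Step 3: the error is small on average.}
Put
\[
\Theta_{s,L}:=(J,[q]_{s,L}),\qquad
\chi:=\bigl([x_i(p)]_{s_i+3L_1},[x_i(\hat p)]_{s_i+3L_1}\bigr),
\]
and let $\psi(s,L):=\dd(\chi\mid\Theta_{s,L})$. Then $0\le\psi\le6L_1$, and $\psi$ is nonincreasing in $L$.

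By (B2), $c$ is equivalent to $(\Theta_{s,L},[x_i(p)]_{s_i+L})$, and similarly for $\hat c$. Also $\hat W/Z_i$ is equivalent to $(\Theta_{s,L'},[x_i(\hat p)]_{s_i+L})$. So (D1) gives
\[
\mathcal E\le\dd(\Theta_{s,L'}\mid\Theta_{s,L})-\dd(\Theta_{s,L'}\mid\Theta_{s,L},\chi)=\psi(s,L)-\psi(s,L').
\]
Integrating in $L$, we get
\[
\lambda^{-1}\int_{L_1}^{2L_1}\bigl(\psi(s,L)-\psi(s,L')\bigr)\,dL\le k\bigl(\psi(s,L_1)-\psi(s,3L_1)\bigr).
\]

Let $s^*$ be obtained from $s$ by adding $3L_1$ to every coordinate except the $i$th. We claim that $\Theta_{s^*,L_1}$ determines $\Theta_{s,3L_1}$. Consider two points with the same value of $x_i$, at $\rho_{s^*}$-distance $O(1)$. They are joined by a path with velocity $a(t)Z_i+e(t)$, where $|a|\lesssim1$, $\int a=0$ and $|e|_s\lesssim\delta^{3L_1}$. The claim now follows from (B2) and (B1).

Thus
\[
\psi(s,L_1)-\psi(s,3L_1)\le\psi(s,L_1)-\psi(s^*,L_1).
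\]
Integrate this over the coordinates of $s$ other than $s_i$. Everything cancels except on a boundary layer of width $O(L_1)$, where $\psi=O(L_1)$. By \eqref{E:transport}, the integral of
\[
\lambda^{-1}\bigl(\dd(W\mid W/Z_{w'})-D\bigr)_+
\]
over $L$ and these coordinates is therefore $O(L_1^2)$, uniformly in $\lambda$ and $s_i\in S_i$. This integrand is continuous in $(s,L)$, so we may integrate in $s_i$ and let $\lambda\to0$.
\end{proof}

\subsection{Proof of Lemma~\ref{L:derivative}}
Fix $j$, and choose a minimal $I$ in which every word containing $j$ ends in $j$. Let $k_B$ be the number of occurrences of $j$ in each word of the block $B$. By \eqref{E:translate}, Lemma~\ref{L:split}, submodularity and \eqref{E:phi},
\[
\partial_jF(s,L)=\sum_Bh(k_B1_B)\ge\sum_{B:\,k_B\ge1}\ \sum_{w\in B}\phi_w^{k_B}.
\]
Apply Lemma~\ref{L:transport} repeatedly, deleting letters from the front of each $w$ until only $j$ remains, and then apply \eqref{E:base}. Since $\sum_Bk_B\#B=b_j$, we obtain
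\[
\frac1{L_1}\int_{L_1}^{2L_1}\int_{R\cap S}\bigl(b_ja_j'(s_j+L)-\partial_jF(s,L)\bigr)_+\,ds\,dL\lesssim L_1.
\]
As $L\to0$, the functions $a_j'(\cdot+L)$ converge to $a_j'$ in $L^1$. Also $\partial_jF(\cdot,L)$ converges weak-$*$ to $\partial_jF$, by (B1). Letting $L_1\to0$ proves the lemma, and with it Proposition~\ref{P:rigid}. \qed

\section{Proof of Theorem~\ref{T:any}}\label{S:any}

We first replace flows by general horizontal curves, keeping all radii equal.

\begin{proposition}\label{P:flex}
Consider a tame system near $p$, definable over $C$, and let $\beta>0$ and $r\ge m$. For $1\le j\le r$, let $\gamma_j$ be a curve definable over $(C,\ell_j)$, with
\[
\dot\gamma_j=\sum_ku_{jk}X_k,\qquad|u_j|,|\dot u_j|\lessapprox1,
\]
on an interval of radius $\approx1$ about a bounded time $t_j$. Suppose that $\rho_{\beta\one}(p,\gamma_j(t_j))\lessapprox1$ and that any $m$ of the vectors $u_j(t_j)$ have determinant $\approx1$ in absolute value. Put $a_j(s):=\dd([t_j]_s\mid C,\ell_j)$, and let $\theta(s)$ be the $m$th largest of $a_1'(s),\dots,a_r'(s)$. Then
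\[
\dd([p]_{\beta\one}\mid C)\ge Q\int_0^\beta\theta(s)\,ds.
\]
\end{proposition}

\begin{proof}
Fix a small $P>0$. Round each $u_j(t_j)$ to a vector $u_j^0$ at precision $\delta^P$, and adjoin these vectors to $C$ to form $C'$. Then $\dd(C'\mid C)\le rmP$.

Any $m$ of the fields $X_j^0:=\sum_ku_{jk}^0X_k$ form a tame system definable over $C'$, with the dual linear combinations $x_j^0$ of the $x_k$ as its functions. For equal radii, its distances are $\approx\rho_{s\one}$.

Divide $[P,\beta]$ into intervals $[s,s+L]$ of a length $L$ that is small compared to $P$. On $[t_j]_s$, the direction of $\gamma_j$ differs from $u_j^0$ by $\lessapprox\delta^P$. By (B2), this arc lies within $\rho_{s\one}$-distance $\lessapprox\delta^P$ of an integral curve of $X_j^0$, which is definable over $(C',\ell_j,[t_j]_s)$. By \eqref{E:compare}, $p$ lies within $\rho_{(s+L)\one}$-distance $\lessapprox1$ of that curve. Along the arc, $x_j^0$ has derivative $1$ up to a negligible error.

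We may therefore apply Proposition~\ref{P:rigid} to any $m$ of the indices. It shows that $\dd([p]_{(s+L)\one}\mid C')-\dd([p]_{s\one}\mid C')$ is at least $Q$ times the $m$th largest of the numbers
\[
\Delta_j(s):=\dd([t_j]_{s+L}\mid C',\ell_j,[t_j]_s).
\]
By (D1), $\Delta_j(s)\le a_j(s+L)-a_j(s)$. For each $j$, the deficits in these inequalities sum to at most $\dd(C'\mid C)$.

Sum over the intervals and let $L\to0$. Lebesgue's differentiation theorem gives
\[
\dd([p]_{\beta\one}\mid C)\ge Q\int_P^\beta\theta-O(P).
\]
Finally, let $P\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:any}]
In the limiting counterexample, use (D2) to choose $p\in\cJ$ with $\dd(p)=-\val\#\cJ$. Choose curves $\ell_1,\dots,\ell_r$ and times $t_1,\dots,t_r$, definably from $p$, that make $p$ a joint. Near $p$ we use a tame frame for the distribution. The hypotheses of Proposition~\ref{P:flex} then hold with $\beta=1$ and $C$ empty.

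Since $\cJ$ is $\delta$-separated and $\varrho$ is doubling \cite{NSW}, the pair $(\ell_j,[t_j]_1)$ determines $p$. Writing $\mathbf n:=-\val N$, we get
\[
a_j(1)\ge\dd(p\mid\ell_j)\ge\dd(p)-\mathbf n .
\]
Since $a_j'\le1$, we have $\sum_ja_j'\le m-1+(r-m+1)\theta$. Also $\int_0^1\sum_ja_j'\ge(r-m+1)\min_ja_j(1)$. Hence
\[
\dd(p)\ge Q\int_0^1\theta\ge Q\Bigl(\dd(p)-\mathbf n-\frac{m-1}{r-m+1}\Bigr).
\]
Solving for $\dd(p)$ contradicts the choice of the counterexample.
\end{proof}

\section{Joints in rank two}\label{S:two}

\subsection{Setup}
Take a limiting counterexample to Theorem~\ref{T:two}, and choose $p,\ell_1,\ell_2$ as before. Put $s_*:=\val(\delta/\vartheta)$. We have $s_*>0$, since otherwise $\dd(p)=0$.

Near $p$, choose coordinates $(x,y,z)\in\R\times\R\times\R^{n-2}$ and a frame $X,Y$ for the distribution with $Xx=Yy=1$ and $Xy=Yx=0$. We may arrange that $dx$ does not vanish on the standard part of either direction at the joint. The two curves can then be parametrized locally as $\Gamma_j(x)$, with
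\[
\dot\Gamma_j=X+f_j'(x)Y,
\]
where $f_j$ has bounded derivatives of all orders. Writing $x_p=x(p)$, we have
\[
\varrho(p,\Gamma_j(x_p))\lesssim\delta,\qquad\nu:=\val\bigl(f_1'(x_p)-f_2'(x_p)\bigr)\le1-s_* .
\]

Put $a_j(s):=\dd([x_p]_s\mid\ell_j)$ and $a:=\min_ja_j(s_*)$. The pair $(\ell_j,[x_p]_{s_*})$ determines $p$, so $a\ge\dd(p)+\val N$. It is therefore enough to prove that
\begin{equation}\label{E:goal}
\dd(p)\ge Qa.
\end{equation}

For $0<\tau_j<a$, let $\sigma_j(\tau_j)\in(0,s_*)$ be the largest $s$ with $a_j(s)=\tau_j$. The function $\sigma_j$ is strictly increasing and right continuous, and $x_p$ branches at $\sigma_j(\tau_j)$ over $\ell_j$. Define the \emph{arcs}
\[
\sfA_j(\tau_j):=(\ell_j,[x_p]_{\sigma_j(\tau_j)}).
\]
We measure their common information, in the spirit of \cite{GaKo}, by
\[
G(\tau):=\sup\{\dd(c):c\text{ is determined by }\sfA_1(\tau_1)\text{ and by }\sfA_2(\tau_2)\}.
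\]
The function $G$ is nondecreasing in each variable, and $0\le G\le\dd(p)$. So \eqref{E:goal} follows by integrating the next proposition along lines close to the diagonal.

\begin{proposition}\label{P:common}
For almost every $\tau\in(0,a)^2$, we have $G(\tau+\eta\one)\ge G(\tau)+Q\eta$ for all sufficiently small $\eta>0$.
\end{proposition}

\subsection{A reference curve}
Write $s_j=\sigma_j(\tau_j)$, $\sfA_j=\sfA_j(\tau_j)$ and $J_j=[x_p]_{s_j}$. Let $\bar x_j$ be the left endpoint of $J_j$. By symmetry, and after discarding a null set, we may assume that $s_1<s_2$. Thus $J_2\subset J_1$. Note that $\nu+s_2<1$.

The following numbers measure how nearly parallel the first curves are along the second arc. For $i\ge1$, let $\omega_i$ be the largest $t\in[0,2]$ such that $\sfA_2$ determines $[f_1^{(i)}(\bar x_2)]_t$. It depends on $\tau_2$ but not on $\tau_1$. Put
\[
\omega^*:=\min_{i\ge1}(\omega_i+is_1).
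\]
For each $\tau_2$, we discard countably many $\tau_1$ so that $\nu+s_2$ and the numbers $\omega_i+is_1$ are all distinct. The set where the conclusion of Proposition~\ref{P:common} fails is measurable, since $G$ is monotone. By Fubini's theorem, it suffices to treat the remaining $\tau$.

Let $0<\omega'\le\min(\omega^*,1)$, and choose $d$ with $ds_1>2$. Let $f_0$ be the polynomial of degree at most $d$ with $f_0(\bar x_1)=0$ whose $i$th derivative at $\bar x_1$, for $1\le i\le d$, is $f_1^{(i)}(\bar x_1)$ rounded to precision $\min(1,\delta^{\omega'-is_1})$. We call $f_0$ the \emph{reference polynomial of precision $\omega'$}. It has bounded coefficients, and
\begin{equation}\label{E:ref}
|f_1^{(i)}-f_0^{(i)}|\lesssim\delta^{\omega'-is_1}\quad\text{on }J_1,\qquad i\ge1.
\end{equation}
Clearly $\sfA_1$ determines $f_0$. So does $\sfA_2$, by Taylor's formula at $\bar x_2$ and the definition of $\omega^*$. Put
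\[
D:=X+f_0'(x)Y,\qquad\tilde y:=y-f_0(x),\qquad g:=f_2-f_0 .
\]
The fields $D,Y$ and the functions $x,\tilde y$ form a tame system, and $\dot\Gamma_2=D+g'Y$.

On $J_2$, the function $g'$ is within $\delta^2$ of its Taylor polynomial of degree $d$ at $\bar x_2$. By \eqref{E:branch}, $x_p$ is at distance $\gtrapprox\delta^{s_2}$ from each complex root of that polynomial. Factoring the polynomial, we see that
\begin{equation}\label{E:remez}
\sup_{J_2}|g'|\lessapprox|g'(x_p)|+\delta^2 .
\end{equation}
We also see that, if $|g'(x_p)|\ge\delta$, then for each $\eta'>0$,
\begin{equation}\label{E:bilip}
\tfrac12\le g'(x)/g'(x_p)\le2\qquad\text{for }x\in[x_p]_{s_2+\eta'} .
\end{equation}

Now let $c$ be any tuple determined by both $\sfA_1$ and $\sfA_2$, and put $t_j:=\sigma_j(\tau_j+\eta)-s_j$. We will find a tuple $c'$, determined by each of $\sfA_1(\tau_1+\eta)$ and $\sfA_2(\tau_2+\eta)$, such that
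\begin{equation}\label{E:gain}
\dd(c'\mid c)\ge Q\eta .
\end{equation}
The threshold for $\eta$ will not depend on $c$, so this will prove Proposition~\ref{P:common}.

\subsection{The parallel case: $\nu+s_2<\omega^*$}
Put $\omega:=\nu+s_2$. Choose $\kappa>0$ with $\omega+\kappa<\min(\omega^*,1)$ and $s_1+\kappa<s_2$, and let $f_0$ have precision $\omega+\kappa$. By \eqref{E:ref}, $|g'(x_p)|\approx\delta^\nu$.

We use the system $(D,Y)$, with $C:=(c,J_1,f_0)$ and $\alpha:=(s_1,\omega)$. Along the first arc, the $Y$-component of the velocity has total $\rho_\alpha$-length $\lesssim\delta^\kappa$, by \eqref{E:ref}. Along the second arc, the $D$-component has total length $\lesssim\delta^\kappa$, and the $Y$-component has total length $\lessapprox1$, by \eqref{E:remez}.

By (B2), the arcs lie within $\rho_\alpha$-distance $\lessapprox\delta^\kappa$ of integral curves of $D$ and of $Y$, respectively. The same holds for $p$, since $\omega+\kappa<1$. For small $\eta$, Proposition~\ref{P:rigid} therefore applies with $\beta:=\alpha+(t_1,t_2)$ and with $\sfA_1,\sfA_2$ in the role of the $\ell_j$.

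Each arc determines $C$, so the first increment in that proposition equals $\eta$. For the second, note that $\tilde y(p)=g(x_p)+O(\delta)$. By \eqref{E:remez}, $\sfA_2$ determines $[\tilde y(p)]_\omega$. By \eqref{E:bilip}, the tuple
\[
\bigl(\sfA_2,\ [x_p]_{s_2+\eta'},\ [\tilde y(p)]_{\omega+t_2}\bigr)
\]
determines $[x_p]_{s_2+t_2}$ for every $\eta'>0$. So the second increment is at least $\eta$.

It follows that $c':=(C,[p]_\beta)$ satisfies \eqref{E:gain}. By the same length estimates, each of the two shorter arcs locates $p$ within $\rho_\beta$-distance $\lessapprox1$. Hence each determines $c'$.

\subsection{The nonparallel case: $\omega^*<\nu+s_2$}
Put $\omega:=\omega^*$, and let $j$ be the unique index with $\omega=\omega_j+js_1$. Choose $\kappa>0$ so that $s_1+\kappa<s_2$, and so that $\omega+\kappa$ is smaller than $\nu+s_2$ and than every $\omega_i+is_1$ with $i\ne j$. Let $f_0$ have precision $\omega$. By \eqref{E:ref}, $|g'(x_p)|\lessapprox\delta^\nu+\delta^{\omega-s_1}$. So \eqref{E:remez} gives
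\begin{equation}\label{E:short}
\int_{J_2}|g'|\lessapprox\delta^{\omega+\kappa}.
\end{equation}
We will show that the first curve and a copy of it form a joint in a jet space.

\smallskip
\emph{Step 1: prolongation.}
If $j=1$, put $\tilde X=D$ and $\tilde Y=Y$, with the functions $x,\tilde y$. If $j\ge2$, adjoin coordinates $y_1,\dots,y_{j-1}$ and put
\[
\tilde X:=D+y_1Y+\sum_{i=1}^{j-2}y_{i+1}\partial_{y_i},\qquad\tilde Y:=\partial_{y_{j-1}},
\]
with the functions $x,y_{j-1}$. Up to sign, successive brackets of $\tilde Y$ with $\tilde X$ give $\partial_{y_{j-2}},\dots,\partial_{y_1},Y$. So the H\"ormander condition holds with standard bounds.

By induction, a word of length $k$ in $\tilde X,\tilde Y$ is a combination, with smooth coefficients, of the $\partial_{y_i}$ and of words of length at most $k$ in $X,Y$. A basis of words upstairs projects to a spanning set downstairs, so its total length is at least $Q$. The new system is therefore tame.

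Put $\alpha:=(s_1,\omega-(j-1)s_1)$; both entries are positive. Where $|y_i|\lesssim\delta^{\omega-is_1}$ for all $i$, the formulas above give
\begin{equation}\label{E:norms}
|D|_\alpha\lesssim\delta^{-s_1},\qquad|X|_\alpha+|Y|_\alpha\lesssim\delta^{-\omega},\qquad|\partial_{y_i}|_\alpha\lesssim\delta^{is_1-\omega}.
\end{equation}
Let $\Delta:=f_1-f_0$, and lift the first arc to
\[
\gamma(x):=\bigl(\Gamma_1(x),\Delta'(x),\dots,\Delta^{(j-1)}(x)\bigr).
\]
By \eqref{E:ref}, the lift stays in the region where \eqref{E:norms} holds. In the time variable $\delta^{-s_1}(x-\bar x_1)$, its velocity is
\begin{equation}\label{E:control}
\delta^{\alpha_1}\tilde X+\bigl(\delta^{js_1-\omega}\Delta^{(j)}\bigr)\,\delta^{\alpha_2}\tilde Y .
\end{equation}
By \eqref{E:ref} again, the coefficient in parentheses and its time derivative are bounded. Put $\tilde p:=\gamma(x_p)$.

\smallskip
\emph{Step 2: a transversal copy.}
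Let $B$ consist of $\sfA_2$, $c$, $f_0$ and the intervals $[f_1^{(i)}(\bar x_2)]_{\omega_i}$ for $1\le i\le j$. It is determined by $\sfA_2$. Take an independent copy $\hat p$ of $p$ over $B$, with associated objects $\hat\ell_1$, $\hat f_1$, $\hat\Gamma_1$, $\hat\gamma$ and $\hat x_p\in J_2$.

At $\bar x_2$, the $i$th derivatives of $f_1$ and $\hat f_1$ differ by $O(\delta^{\omega_i})$ for $1\le i\le j$. For $i=j$ they differ by $\gtrapprox\delta^{\omega_j}$, by the maximality of $\omega_j<2$ and \eqref{E:branch}. By \eqref{E:ref}, the $i$th difference varies by $O(\delta^{\omega-is_1+s_2-s_1})$ on $J_2$. Hence, throughout $J_2$,
\begin{equation}\label{E:jets}
|f_1^{(i)}-\hat f_1^{(i)}|\lesssim\delta^{\omega-is_1+\kappa}\quad(1\le i<j),\qquad|f_1^{(j)}-\hat f_1^{(j)}|\approx\delta^{\omega-js_1}.
\end{equation}
In particular, the normalized velocities \eqref{E:control} of $\gamma$ and $\hat\gamma$ at $x_p$ are at an angle $\approx1$.

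Next we show that
\begin{equation}\label{E:close}
\rho_\alpha(\tilde p,\hat\gamma(x))\lessapprox\delta^\kappa\qquad\text{for all }x\in J_2 .
\end{equation}
Keeping the $y_i$ fixed, move from $\Gamma_1(x_p)$ to $\Gamma_2(x_p)$ by a horizontal path of length $O(\delta)$. Follow $\Gamma_2$ to $\Gamma_2(\hat x_p)$, cross to $\hat\Gamma_1(\hat x_p)$ by another such path, and follow $\hat\Gamma_1$ to $\hat\Gamma_1(x)$. Finally, adjust the $y_i$. By \eqref{E:norms}, together with \eqref{E:ref}, \eqref{E:short} and \eqref{E:jets}, each of these moves has $\rho_\alpha$-length $\lessapprox\delta^\kappa$. This proves \eqref{E:close}.

\smallskip
\emph{Step 3: the gain.}
Put $C:=(c,J_1,f_0,[\tilde p]_\alpha)$. It is determined by $(\ell_1,J_1)$. By \eqref{E:close} and the equality of types, it is also determined by $(\hat\ell_1,J_1)$.

In the chart of Lemma~\ref{L:chart} at $[\tilde p]_\alpha$, the fields $\delta^{\alpha_1}\tilde X$ and $\delta^{\alpha_2}\tilde Y$ form a tame system, after we recenter and rescale the two functions. For small $\eta$, \eqref{E:jets} and \eqref{E:close} allow us to apply Proposition~\ref{P:flex} with $r=m=2$ and $\beta=t_1$. We apply it to the point $\tilde p$ and the curves $\gamma$ and $\hat\gamma$, both at the time corresponding to $x_p$.

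For $t<\kappa$ we have $[x_p]_{s_1+t}=[\hat x_p]_{s_1+t}$. So both curves have the profile $t\mapsto a_1(s_1+t)-a_1(s_1)$, and we obtain
\[
\dd([\tilde p]_{\alpha+t_1\one}\mid C)\ge Q\eta .
\]
Thus $c':=(C,[\tilde p]_{\alpha+t_1\one})$ satisfies \eqref{E:gain}.

By \eqref{E:control}, $c'$ is determined by $\sfA_1(\tau_1+\eta)$. By \eqref{E:close} and \eqref{E:compare}, the copy $\hat c'$ is determined by $(B,p)$ when $\eta$ is small. By independence, it is then determined by $B$. Hence $c'$ is determined by $B$, and so by $\sfA_2$. This completes the proofs of Proposition~\ref{P:common} and Theorem~\ref{T:two}. \qed

\subsection{Proof of Theorem~\ref{T:kakeya}}
We return to the standard setting. If $m=2$, let $r=2$. Otherwise let $r$ be the least integer with $r\ge m+2m/\eps$. Put $A:=\binom{r-1}{m-1}$.

Fix $1\le\mu\le N$, and let $\cP_\mu:=\{p\in\cP:\mu_A(p)\ge\mu\}$. Draw $r$ independent batches of $\lceil N/\mu\rceil$ curves each, uniformly from $\cL$ and with replacement.

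Given $p\in\cP_\mu$, we try to choose one direction at $p$ from each batch in turn. At each stage, there are $A$ hyperplanes such that the span of any $m-1$ or fewer earlier directions lies in one of them. At least $\mu$ curves are $\delta$-incident to $p$ in a direction at distance at least $\vartheta$ from all these hyperplanes. The next batch contains such a curve with probability at least $1/2$.

So with probability at least $2^{-r}$, the point $p$ is a $(\delta,\vartheta^{m-1},r)$-joint of the sampled curves. We now apply Theorem~\ref{T:any}. When $m=2$, we instead split $\cP$ into $O(1)$ sets that are $(\delta/\vartheta)$-separated and apply Theorem~\ref{T:two}. In both cases,
\[
\#\cP_\mu\lesssim\delta^{-2\eps}(N/\mu)^{\frac Q{Q-1}}.
\]
Only $\delta^{-O(1)}$ points of $\cP$ are incident to a curve, so the values $\mu\le\delta^{C}N$ contribute $O(N^{Q/(Q-1)})$ in total when $C$ is large. Summing over the remaining $O(1+\log(1/\delta))$ dyadic values of $\mu$ proves the theorem with $3\eps$ in place of $\eps$. \qed

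\end{document}
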